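\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}
\title{When Is Time-Division Optimal for Covert Communication over Broadcast Channels?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tan and Lee gave a sufficient condition for time-division to achieve the covert capacity region of a two-receiver discrete memoryless broadcast channel. We give a weaker single-letter condition and show that it is sufficient for any number of receivers. It is also necessary for every two-receiver channel in which the covert capacities are distinct and the warden's output distributions are affinely independent. It is necessary, too, for every binary-input channel with any number of receivers. Neither of the two hypotheses for two receivers can be removed: if either one is dropped, the optimality of time-division is algorithmically undecidable. In particular, no algorithm approximates the covert capacity region of a general two-receiver broadcast channel.
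\end{abstract}

\section{Introduction}
In covert communication, a transmitter must deliver messages while a warden remains unable to tell that anything is being sent. For most channels the number of bits that can be delivered in $n$ uses is of order $\sqrt n$~\cite{BGT}. For a single receiver the best constant, called the covert capacity, is known~\cite{Bloch,WWZ}.

Tan and Lee~\cite{TL} studied a broadcast channel (BC) with two receivers of covert capacities $L_1^*\ge L_2^*$. They proved that time-division is optimal whenever
\begin{equation}
\frac{I(X;Y_1)}{L_1^*}\le\frac{I(X;Y_2)}{L_2^*}\qquad\text{for all }P_X. \label{eq:TL}
\end{equation}
They asked what happens when \eqref{eq:TL} fails, and what happens with more receivers. In this paper we look for the exact set of channels on which time-division is optimal.

\subsection{Related Work}
Steinberg and Wigger determined the covert capacity region of degraded BCs and showed that superposition coding can outperform time-division~\cite{SW1}. They later derived a covert form of Marton's inner bound for general BCs~\cite{SW2}. The scheme in our necessity proof is an instance of that bound. What we add is a choice of parameters that beats time-division as soon as a matching converse condition fails.

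Without a warden, Beigi~\cite{Beigi} characterized, under a technical assumption, the two-receiver BCs for which time-division is optimal. Theorem~\ref{thm:main}(c) below is a covert, many-receiver counterpart of his result. Time-division for wide-band BCs was studied in~\cite{LTU}. For general ordinary BCs, Marton's bound~\cite{Marton} is not tight~\cite{HLL}, and the characterization in~\cite{SS} uses auxiliary alphabets of unbounded size.

Capacities of relay and interference networks have recently been shown to be uncomputable; see Wydaeghe~\cite{Wyd} and the work of Peng and others discussed there. Our negative result is in the same spirit. It rests on the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky and Vidick~\cite{AL1,AL2}.

\subsection{Main Contribution}
We add an explicit nonnegative term to the right-hand side of \eqref{eq:TL}. Theorem~\ref{thm:main} shows that the resulting condition is always sufficient. It is necessary for two-receiver channels that satisfy two nondegeneracy hypotheses. For binary inputs the new term vanishes, and we obtain an exact criterion for any number of receivers with no further hypothesis.

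One would like a checkable criterion for all channels. Theorem~\ref{thm:undec} shows that there is none, already for two receivers and whichever of the two hypotheses is dropped.

\subsection{Intuition Behind the Main Result}
The covertness constraint bounds a Euclidean norm of the perturbation seen by the warden. Near a time-division scheme this norm is approximately linear, so every input letter has a price. A letter whose price exceeds its value to the weaker receiver has some slack, and this slack can absorb a violation of \eqref{eq:TL}.

A larger violation can be exploited by superposition coding, provided that the stronger receiver decodes the cloud center. If some letter is optimal for both receivers and $L_1^*>L_2^*$, then padding the cloud center with that letter makes it decodable at no loss. Otherwise such padding need not exist. An arbitrary ordinary BC can then be hidden among the letters that time-division does not use.

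\subsection{Paper Outline}
Section~\ref{sec:form} gives the model and Section~\ref{sec:res} the results. The two theorems are proved in Sections~\ref{sec:pf1} and~\ref{sec:pf2}. Section~\ref{sec:concl} lists what remains open. The Appendix proves an auxiliary fact about ordinary BCs.

\subsection{Notation}
Logarithms are natural, except in the Appendix, and $[n]=\{1,\dots,n\}$. For a function $g$ and a finite measure $\mu$ on the input alphabet, $g(\mu):=\sum_x\mu(x)g(x)$. We write $I_j(P)$ for $I(X;Y_j)$ when $X\sim P$. Standard facts about ordinary BCs can be found in~\cite{EK}.

\section{Problem Formulation}\label{sec:form}
All alphabets are finite. A memoryless BC has input $X\in\calX$, outputs $Y_1,\dots,Y_N$ at the receivers, and output $Z\in\calZ$ at the warden. Given $X=x$, the output $Y_j$ has law $W_j(\cdot|x)$ and $Z$ has law $Q_x$. The letter $0\in\calX$ is sent when the transmitter is silent. As in~\cite{TL}, we assume that $Q_0$ has full support, that $Q_0$ is not a mixture of the other $Q_x$, and that $W_j(\cdot|x)\ll W_j(\cdot|0)$ for all $j$ and $x$. We discard receivers whose output does not depend on the input.

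The messages $M_1,\dots,M_N$ and a secret key $S$ are independent and uniform on finite sets. The key may be arbitrarily long. The encoder maps the messages and the key to $X^n$, and receiver $j$ estimates $M_j$ from $(Y_j^n,S)$.

\begin{definition}
Fix $\delta>0$. A vector $L\in\bbR_+^N$ is achievable if there are codes with vanishing error probability such that $D(P_{Z^n}\|Q_0^{\times n})\le\delta$ and $\liminf_n H(M_j)/\sqrt{n\delta}\ge L_j$ for all $j$. The covert capacity region $\calL_\delta$ is the closure of the set of achievable vectors.
\end{definition}

Put
\[
d_j(x):=D\big(W_j(\cdot|x)\|W_j(\cdot|0)\big),\qquad q(x):=Q_x-Q_0,\qquad
\langle f,f'\rangle:=\frac12\sum_z\frac{f(z)f'(z)}{Q_0(z)},
\]
and let $\|\cdot\|$ be the associated norm. Then $D(Q_0+f\|Q_0)=(1+o(1))\|f\|^2$ as $f\to0$. Below, $\mu$ denotes a nonnegative measure on $\calX\setminus\{0\}$.

\begin{theorem}[Bloch~\cite{Bloch}; Wang, Wornell and Zheng~\cite{WWZ}]
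The covert capacity of receiver $j$ alone is
\begin{equation}
L_j^*=\max\{d_j(\mu):\|q(\mu)\|\le1\}. \label{eq:Lstar}
\end{equation}
\end{theorem}

We say that \emph{time-division is optimal} if
\[
\calL_\delta=\Big\{L\in\bbR_+^N:\ \sum_{j=1}^N L_j/L_j^*\le1\Big\}.
\]

\section{Main Results}\label{sec:res}
\subsection{A Condition on BCs}
Let $\mu_j$ attain \eqref{eq:Lstar} and put $v_j:=q(\mu_j)$, a unit vector. The \emph{slack} of the letter $x$ for receiver $j$ is
\begin{equation}
s_j(x):=\langle v_j,q(x)\rangle-d_j(x)/L_j^*. \label{eq:slack}
\end{equation}
By \eqref{eq:Lstar}, $L_j^*+td_j(x)\le L_j^*\|v_j+tq(x)\|$ for $t\ge0$. Differentiating at $t=0$ gives $s_j\ge0$. Also $s_j(0)=s_j(\mu_j)=0$, so $s_j$ vanishes on the support of $\mu_j$. If $\mu$ is another maximizer, then $s_j(\mu)\ge0$ gives $\langle v_j,q(\mu)\rangle\ge1$, and so $q(\mu)=v_j$. Thus $v_j$ and $s_j$ do not depend on the choice of $\mu_j$.

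\begin{condition}\label{cond}
For some numbering of the receivers with $L_1^*\ge\dots\ge L_N^*$, there are functions $g_1,\dots,g_{N-1}$ on $\calX$ with $\sum_jg_j\le s_N$ such that
\[
\frac{I_j(P)}{L_j^*}\le\frac{I_{j+1}(P)}{L_{j+1}^*}+g_j(P)\qquad\text{for all $P$ and all }j<N.
\]
\end{condition}

For two receivers the condition reads
\begin{equation}
\frac{I(X;Y_1)}{L_1^*}\le\frac{I(X;Y_2)}{L_2^*}+\bbE[s_2(X)]\qquad\text{for all }P_X. \label{eq:two}
\end{equation}
When all slacks vanish, it reads
\begin{equation}
L_1^*\ge\dots\ge L_N^*\quad\text{and}\quad \frac{I(X;Y_1)}{L_1^*}\le\dots\le\frac{I(X;Y_N)}{L_N^*}\quad\text{for all }P_X. \label{eq:chain}
\end{equation}

\subsection{When Time-Division is Optimal}
\begin{theorem}\label{thm:main}
The following hold for every $\delta>0$.
\begin{enumerate}
\item[(a)] If Condition~\ref{cond} holds, then time-division is optimal.
\item[(b)] Let $N=2$ and $L_1^*>L_2^*$, and let the distributions $Q_x$, $x\in\calX$, be affinely independent. Then time-division is optimal if and only if \eqref{eq:two} holds.
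\item[(c)] Let $N$ be arbitrary and let all slacks vanish, as they do when $|\calX|=2$. Then time-division is optimal if and only if \eqref{eq:chain} holds for some numbering of the receivers.
\end{enumerate}
\end{theorem}

\subsection{Remarks on the Main Theorem}
\begin{enumerate}
\item Part (a) with $N=2$ and $g_1=0$ is the main theorem of~\cite{TL}. Part (c) shows that \eqref{eq:TL} is necessary for binary inputs, where in the case of a tie either numbering is allowed.

\item For larger alphabets \eqref{eq:TL} is not necessary. Let $\calX=\{0,1,2\}$ and
\[
Q_0=(\tfrac13,\tfrac13,\tfrac13),\qquad Q_1=(\tfrac12,\tfrac14,\tfrac14),\qquad Q_2=(\tfrac12,\tfrac12,0),
\]
so that $q(2)-q(1)\perp q(1)$. Receiver 1 sees $\mathbf 1\{X\ne0\}$ through a binary symmetric channel with crossover probability $1/4$. Receiver 2 sees $\mathbf 1\{X=1\}$ through the same channel, followed by an erasure of probability $1/2$. Then $L_1^*=2L_2^*=d_1(1)/\|q(1)\|$, $s_2(1)=0$ and $s_2(2)=\|q(1)\|$. Let $J(p)$ be the mutual information of the binary symmetric channel with input $\mathrm{Bern}(p)$. Inequality \eqref{eq:two} becomes $J(p_1+p_2)\le J(p_1)+p_2J'(0)$, which holds by concavity. So time-division is optimal, although \eqref{eq:TL} fails at $(p_1,p_2)=(0,1/2)$.

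\item If $|\calZ|\ge|\calX|$, part (b) applies to Lebesgue-almost every channel. Affine independence is then generic. Moreover, shrinking all the differences $W_1(\cdot|x)-W_1(\cdot|0)$ by a common factor strictly decreases $L_1^*$, so ties form a null set.
\end{enumerate}

\subsection{On the Remaining Two-Receiver BCs}
\begin{theorem}\label{thm:undec}
Consider either of the following classes of two-receiver channels with rational transition probabilities:
\begin{enumerate}
\item[(a)] the $Q_x$ are affinely independent and $L_1^*=L_2^*$;
\item[(b)] $L_1^*>L_2^*$ and $|\calZ|=2$.
\end{enumerate}
No algorithm decides, for a given channel in the class, whether time-division is optimal. This remains true if the algorithm is also given a rational $\gamma>0$ and is promised that either time-division is optimal or some $L\in\calL_\delta$ has $L_1/L_1^*+L_2/L_2^*\ge1+\gamma$.
\end{theorem}

The promise version shows that the obstacle is not the exact comparison of real numbers. It also implies that no algorithm approximates $\calL_\delta$ to a prescribed accuracy.

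\section{Proof of Theorem~\ref{thm:main}}\label{sec:pf1}
\subsection{Preliminaries}
Let $\bar P$ be the average of the laws of $X_1,\dots,X_n$ under a code. As in~\cite{WWZ}, we have $\delta\ge nD(Q_0+q(\bar P)\|Q_0)$. Hence
\begin{equation}
n\|q(\bar P)\|\le(1+o(1))\sqrt{n\delta}. \label{eq:budget}
\end{equation}
Using $W_j(\cdot|0)^{\times n}$ as a reference output law gives
\begin{equation}
I(X^n;Y_j^n)\le n\,d_j(\bar P). \label{eq:golden}
\end{equation}
The first lemma is a weighted form of the telescoping argument of Csisz\'ar and K\"orner.

\begin{lemma}\label{lem:tensor}
Let $0\le w\le w'$. If two memoryless channels satisfy $wI(X;Y)-w'I(X;Y')\le\bbE g(X)$ for all $P_X$, then $wI(X^n;Y^n)-w'I(X^n;Y'^n)\le\sum_i\bbE g(X_i)$ for all $P_{X^n}$.
\end{lemma}
\begin{IEEEproof}
Let $V_i=(Y_1,\dots,Y_{i-1},Y'_{i+1},\dots,Y'_n)$. Replacing one output at a time gives
\[
I(X^n;Y^n)-I(X^n;Y'^n)=\sum_i\big[I(X_i;Y_i|V_i)-I(X_i;Y_i'|V_i)\big].
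\]
Also $I(X^n;Y'^n)=\sum_iI(X_i;Y_i'|Y'_{i+1},\dots,Y'_n)\ge\sum_iI(X_i;Y'_i|V_i)$. Multiply the identity by $w$ and subtract $w'-w$ times this inequality. Then apply the hypothesis given each value of $V_i$.
\end{IEEEproof}

Call $(R,P)$ an \emph{ordinary pair} if, with the warden ignored, there are codes of all lengths whose error probability vanishes, whose rate vectors tend to $R$, and whose transmitted codeword has type tending to $P$ in probability. These pairs form a convex set, by concatenation. Let $\calC$ be the closed convex cone generated by them, with $P$ restricted to $\calX\setminus\{0\}$. The next lemma uses secret time slots, an idea from~\cite{BGT}.

\begin{lemma}\label{lem:transfer}
If $(R,\mu)\in\calC$ and $\|q(\mu)\|\le1$, then $R\in\calL_\delta$.
\end{lemma}
\begin{IEEEproof}
Since $\calL_\delta$ is closed, it suffices to achieve $aR$ for an ordinary pair $(R,P)$ and $a>0$ with $a\|q(P)\|<1$. Choose $\nu$ with $\nu(x)>aP(x)$ for all $x\ne0$ and $\|q(\nu)\|<1$. Let $P_n$ be a rational distribution with $P_n(x)=(1+o(1))\nu(x)\sqrt{\delta/n}$ for $x\neq0$.

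The key supplies a sequence with law $P_n^{\times n}$ and an independent uniform permutation of $[n]$. The encoder forms an ordinary codeword of length $k=\lfloor a\sqrt{n\delta}\rfloor$. If possible, it rearranges the key sequence so that it begins with this codeword. By the law of large numbers this is possible with probability tending to one. In either case it then applies the permutation and transmits the result. The receivers undo the permutation and decode from the first $k$ outputs.

The transmitted sequence is exchangeable and has the type of the key sequence, so its law is exactly $P_n^{\times n}$. The warden's divergence is therefore $nD(Q_0+q(P_n)\|Q_0)\to\delta\|q(\nu)\|^2<\delta$.
\end{IEEEproof}

If $P_t$ equals $t\mu$ away from $0$, then
\begin{equation}
I_j(P_t)=t\,d_j(\mu)-D\big(P_tW_j\|W_j(\cdot|0)\big)=t\,d_j(\mu)+O(t^2). \label{eq:sparse}
\end{equation}
Hence $(L_j^*e_j,\mu_j)\in\calC$, where $e_j$ is the $j$-th unit vector. Lemma~\ref{lem:transfer} and the triangle inequality now show that the time-division region is always achievable.

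\subsection{Sufficiency of Condition~\ref{cond}}
Let $T_j=(S,M_{j+1},\dots,M_N)$ for $0\le j\le N$. By Fano's inequality,
\[
(1-o(1))H(M_j)-1\le I(M_j;Y_j^n|T_j)=I(X^n;Y_j^n|T_j)-I(X^n;Y_j^n|T_{j-1}).
\]
Divide by $L_j^*$ and sum over $j$. The right-hand side becomes
\[
\frac{I(X^n;Y_N^n|S)}{L_N^*}+\sum_{j<N}\bigg[\frac{I(X^n;Y_j^n|T_j)}{L_j^*}-\frac{I(X^n;Y_{j+1}^n|T_j)}{L_{j+1}^*}\bigg].
\]
Apply \eqref{eq:golden} given $S$ and Lemma~\ref{lem:tensor} given $T_j$. The last expression is at most
\[
n\Big[\frac{d_N(\bar P)}{L_N^*}+\sum_{j<N}g_j(\bar P)\Big]\le n\langle v_N,q(\bar P)\rangle\le n\|q(\bar P)\|.
\]
Now \eqref{eq:budget} gives $\sum_jL_j/L_j^*\le1$. This proves (a), and the ``if'' parts of (b) and (c).

\subsection{Necessity of Condition~\ref{cond}}
\begin{lemma}\label{lem:nec}
Suppose that time-division is optimal. Then $v_1=\dots=v_N$. Moreover, let $i\ne j$, and suppose that some distribution $P'$ satisfies
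\begin{equation}
s_j(P')=0\quad\text{and}\quad d_i(P')-I_i(P')>d_j(P')-I_j(P'). \label{eq:pad}
\end{equation}
Then $I_i(P)/L_i^*\le I_j(P)/L_j^*+s_j(P)$ for all $P$.
\end{lemma}
\begin{IEEEproof}
Let $(R,\mu)\in\calC$. Apply Lemma~\ref{lem:transfer} to a multiple of $(L_j^*e_j,\mu_j)+t(R,\mu)$. Since time-division is optimal, $1+t\sum_kR_k/L_k^*\le\|v_j+tq(\mu)\|$. Differentiating at $t=0$ gives
\begin{equation}
\sum_kR_k/L_k^*\le\langle v_j,q(\mu)\rangle\qquad\text{for all $(R,\mu)\in\calC$ and all $j$}. \label{eq:price}
\end{equation}
The choice $(L_i^*e_i,\mu_i)$ yields $\langle v_j,v_i\rangle\ge1$, so $v_i=v_j$.

For the second claim we use randomized time-division~\cite{HP}. Let $U$ equal $1$, $2$ and $0$ with probabilities $t$, $\beta t$ and $1-t-\beta t$. In these three cases let $X\sim P$, $X\sim P'$ and $X=0$, respectively. Put $\mu=P+\beta P'$ on $\calX\setminus\{0\}$. By \eqref{eq:sparse}, as $t\to0$,
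\[
I(U;Y_k)/t\to d_k(P)-I_k(P)+\beta\,[d_k(P')-I_k(P')].
\]
By \eqref{eq:pad}, we may fix $\beta$ so large that $I(U;Y_i)\ge I(U;Y_j)$ for all small $t$.

Both receivers can then decode a $U$-codeword of rate below $I(U;Y_j)$, and we let it carry data for receiver $j$. The slots with $U=1$ carry a satellite codeword for receiver $i$, and those with $U=2$ carry one for receiver $j$. Dividing the rates by $t$ and letting $t\to0$, we obtain $(R,\mu)\in\calC$ with
\[
R_i=I_i(P),\qquad R_j=d_j(\mu)-I_j(P),
\]
and all other rates zero. By \eqref{eq:price} and \eqref{eq:slack}, $I_i(P)/L_i^*-I_j(P)/L_j^*\le s_j(\mu)=s_j(P)$.
\end{IEEEproof}

Assume now that time-division is optimal.

In case (b), the map $\mu\mapsto q(\mu)$ is injective, so $v_1=v_2$ forces $\mu_1=\mu_2$. Since $d_1(\mu_2)=L_1^*>L_2^*=d_2(\mu_2)$, some letter $x$ in the support of $\mu_2$ has $d_1(x)>d_2(x)$. The point mass at $x$ satisfies \eqref{eq:pad} with $(i,j)=(1,2)$, and \eqref{eq:two} follows.

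In case (c), the function $d_j/L_j^*=\langle v_j,q(\cdot)\rangle$ does not depend on $j$. If $L_i^*>L_j^*$, then a point mass at any letter with $d_j(x)>0$ satisfies \eqref{eq:pad}. Hence $I_i/L_i^*\le I_j/L_j^*$ everywhere. If $L_i^*=L_j^*$, then $d_i=d_j$. In that case either $I_j\le I_i$ everywhere, or some $P'$ satisfies \eqref{eq:pad} and then $I_i\le I_j$ everywhere. So receivers of equal covert capacity are pairwise comparable and can be sorted. This gives \eqref{eq:chain}. \hfill\IEEEQED

\section{Proof of Theorem~\ref{thm:undec}}\label{sec:pf2}
We show that a test for the optimality of time-division would compute the sum capacity of every ordinary BC. This contradicts the following fact, which is proved in the Appendix.

\begin{proposition}\label{prop}
No algorithm, given an ordinary two-receiver BC with rational transition probabilities and a rational $\eps>0$, computes its sum capacity to within $\eps$.
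\end{proposition}

Fix such a BC, with outputs $O_1,O_2$, individual capacities $C_1,C_2$ and sum capacity $C$. Marton's bound~\cite{Marton}, applied to $k$ uses, states that
\begin{equation}
I(U_1;O_1^k)+I(U_2;O_2^k)-I(U_1;U_2)\le kC \label{eq:marton}
\end{equation}
whenever $(U_1,U_2)$, the input and the outputs form a Markov chain in this order.

\subsection{The Covert Channel}
Let $\eps>0$ and $t\ge\max(C_1,C_2)+\eps$ be rational. Choose $m$ so that $2\log(e\tau)\le m\eps$, where $\tau=(m+1)^b$ and $b$ is the size of the larger output alphabet. Choose $\lambda_1,\lambda_2\in(mt,m(t+\eps))$ with $e^{-\lambda_j}$ rational. We take $\lambda_1=\lambda_2$ in case (a) and $\lambda_1>\lambda_2$ in case (b).

The input letters are $0$, two \emph{markers} $*_1$ and $*_2$, and the \emph{data letters}, which are the input strings of length $m$ of the ordinary BC. In case (a) the two markers are the same letter. Receiver $j$ sees $Y_j=(Y_j',Y_j'')$, whose components are conditionally independent given $X$:
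\begin{itemize}
\item If $X$ is a data letter, $Y_j'$ is the output $O_j^m$ of the ordinary BC. Otherwise $Y_j'$ has the law $\rho_j$ obtained by choosing a type of length $m$ uniformly, and then a string of that type uniformly.
\item $Y_j''=1$ if $X=*_j$, and $Y_j''\sim\mathrm{Bern}(e^{-\lambda_j})$ otherwise. In case (a) we let $Y_1''=Y_2''=:Y''$.
\end{itemize}
The warden sees a bit that is $\mathrm{Bern}(1/3)$ if $X=0$ and equals $1$ otherwise. With this bit alone, $\|q(\mu)\|$ is the total mass of $\mu$. In case (a) the warden also sees a symbol in $\calX$. If $X$ is a data letter, this symbol is a copy of $X$ with probability $\eta$; in all other circumstances it is uniform. This makes the $Q_x$ affinely independent. We take the rational $\eta>0$ so small that
\begin{equation}
\|q(x)\|\le(t+3\eps)/(t+2\eps)\qquad\text{for all }x. \label{eq:eta}
\end{equation}
In both cases $\|q(*_j)\|=1$. Also $\|q(\mu)\|$ is at least the total mass of $\mu$, by data processing for the chi-squared distance.

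There are at most $\tau$ types, so $\rho_j\ge\tau^{-1}P^{\times m}$ for every output distribution $P$. Taking $P$ to be capacity-achieving shows that $d_j(x)\le mC_j+\log\tau<\lambda_j$ for data letters. Since $d_j(*_j)=\lambda_j$, we obtain $L_j^*=\lambda_j$. So the channel lies in the required class.

\subsection{The Positions of Data Letters Carry Little Information}
\begin{lemma}\label{lem:sim}
Let $(U_1,U_2)$, $X^n$ and the outputs form a Markov chain, and let $K$ be the number of data letters in $X^n$. Then
\[
I(U_1;Y_1'^n)+I(U_2;Y_2'^n)-I(U_1;U_2)\le m(C+\eps)\,\bbE K+3\log(n+1)+2.
\]
\end{lemma}
\begin{IEEEproof}
Conditioning on $K$ changes each of the three terms by at most $\log(n+1)$. We may thus assume that $K=k\ge1$, and we simulate $Y_j'^n$ from $km$ uses of the ordinary BC.

Let the common randomness $\Omega$ consist of independent uniform maps $\phi_1,\phi_2,\dots$ from $[n]$ to $[k\tau]$, and independent uniform permutations $\sigma_1,\dots,\sigma_n$ of the $m$ coordinates of a string. Let $G$ be the first index for which $\phi_G$ maps the $k$ data slots bijectively onto $[k]$. It is geometric with parameter $k!/(k\tau)^k\ge(e\tau)^{-k}$, so $H(G)\le k\log(e\tau)+1$. For each data slot $i$, send $\sigma_i(X_i)$ as block number $\phi_G(i)$.

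Given $G$, $\Omega$ and its $k$ output blocks, receiver $j$ fills the $n$ slots as follows. If $\phi_G(i)\le k$, it applies $\sigma_i^{-1}$ to block number $\phi_G(i)$. At the data slots this produces the correct joint law.

Now condition on $X^n$, on the values of $\phi_G$ and $\sigma_i$ at the data slots, and on the output blocks. At the other slots the pairs $(\phi_G(i),\sigma_i)$ are still independent and uniform. For such a slot, the rule above spreads mass $1/(k\tau)$ uniformly over the type class of each block. No class receives more than $1/\tau$, so this sub-probability measure is dominated by $\rho_j$. When $\phi_G(i)>k$, the receiver draws a fresh sample from the normalized remainder. The non-data slots are then i.i.d.\ with law $\rho_j$, as required.

It follows that $I(U_j;Y_j'^n)\le I(U_j;O_j^{km}|\Omega)+H(G)$. Since $\Omega$ is independent of $(U_1,U_2,X^n)$, applying \eqref{eq:marton} given $\Omega$ completes the proof.
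\end{IEEEproof}

\subsection{Completing the Reduction}
Suppose first that $C\le t-\eps$. Let $K_j$ count the occurrences of $*_j$ in the transmitted word. As in \eqref{eq:golden}, $I(X^n;Y_j''^n)\le\lambda_j\bbE K_j$. In case (b) we use
\[
I(M_j;Y_j^n|S)\le I(M_j;Y_j'^n|S)+\lambda_j\bbE K_j
\]
and apply Lemma~\ref{lem:sim} given $S$. In case (a) we use the identity
\[
\sum_jI(M_j;Y_j^n|S)=I(M_1,M_2;Y''^n|S)+\sum_jI(M_j;Y_j'^n|S,Y''^n)-I(M_1;M_2|S,Y''^n)
\]
and apply Lemma~\ref{lem:sim} given $(S,Y''^n)$. Since $m(C+\eps)\le\lambda_j$, both cases give
\[
\sum_j\frac{I(M_j;Y_j^n|S)}{\lambda_j}\le n\big(1-\bar P(0)\big)+O(\log n)\le n\|q(\bar P)\|+O(\log n).
\]
By \eqref{eq:budget} and Fano's inequality, time-division is optimal.

Suppose next that $C\ge t+3\eps$. Take a good code for the ordinary BC and use random coding over its blocks, with its messages as independent auxiliary variables. In the limit this gives $(R,P)\in\calC$ with $R_1+R_2=mC$ and $P$ a distribution on the data letters. By Lemma~\ref{lem:transfer} and \eqref{eq:eta}, some $L\in\calL_\delta$ has $L_1+L_2\ge m(t+2\eps)$. Hence $L_1/L_1^*+L_2/L_2^*\ge1+\gamma$ with $\gamma=\eps/(t+\eps)$.

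Finally, $C_1$ and $C_2$ are computable, and $\max(C_1,C_2)\le C\le C_1+C_2$. Let $t$ run over a finite grid of spacing $5\eps$ that starts between $\max(C_1,C_2)+\eps$ and $\max(C_1,C_2)+2\eps$ and passes $C_1+C_2$. At most one grid point violates the promise. Run the supposed algorithm on all the points in parallel, until at most one run has not halted. The answers locate $C$ to within a fixed multiple of $\eps$, contrary to Proposition~\ref{prop}. \hfill\IEEEQED

\section{Conclusion and Future Work}\label{sec:concl}
For two receivers, a single inequality characterizes the optimality of time-division outside two degenerate classes, and the question is undecidable inside each of them. For binary inputs the characterization holds for any number of receivers. Two problems remain.
\begin{enumerate}
\item For $N\ge3$ with nonzero slacks, we have proved only that Condition~\ref{cond} is sufficient. We do not know whether distinct covert capacities and affine independence lead to an exact criterion there.
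\item Lemma~\ref{lem:transfer} uses a long key. We have not determined how much key is needed to beat time-division.
\end{enumerate}

\appendices
\section{Proof of Proposition~\ref{prop}}
Logarithms are now to base 2, and the notation is local to this appendix. We encode permutations as repetition patterns in a random array, build a channel that charges for entries that are not repeats, and turn that channel into a BC.

We use Shearer's inequality in the following form. If a random set $S$ is independent of $(u,Z)$ and contains each index with probability $p$, then $H(u_S|S,Z)\ge pH(u|Z)$. We also use two published results.

\emph{Subgroup tests.} A subgroup test consists of a finite set $\calG$ of generators, a finite set $\calW$ of reduced words in the free group on $\calG$, and a rational-valued function $D:2^{\calW}\to[0,1]$. (In the language of~\cite{AL1}, $D$ is the average of the challenges.) Permutations $\pi=(\pi_s)_{s\in\calG}$ of $[n]$ define a permutation $\pi_w$ for each word $w$, and
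\[
\val(\pi):=\frac1n\sum_{i=1}^nD\big(\{w\in\calW:\pi_w(i)=i\}\big).
\]
By~\cite{AL1,AL2}, no algorithm approximates $\sup_{n,\pi}\val(\pi)$ to a prescribed accuracy.

\emph{The FKN theorem}~\cite{FKN}. Let a $\{0,1\}$-valued function on the uniform Boolean cube have Fourier weight $W$ on the levels above one. Then it differs from some function of at most one coordinate on an $O(W)$ fraction of the cube, with an absolute constant.

\subsection{Labelings and Probes}
Fix a subgroup test. Enlarging $\calW$, we may assume that it contains the empty word $e$ and the generators, and is closed under deleting the first letter. For a small rational $\beta>0$ there is a random subset of $\calW$ that misses each $V\subseteq\calW$ with probability
\[
2^{-|V|}\big(1+\beta\,\mathbf 1\{e\in V\}\,[D(V)-D(\{e\})]\big).
\]
Indeed, M\"obius inversion gives a small perturbation of the uniform law. Draw such a subset independently at each position of $[n]$, and let $\Theta_w$ be the set of positions whose subset contains $w$. Each $\Theta_w$ is a uniform subset of $[n]$.

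Given $\pi$ and $i$, group the words according to the value of $\pi_w(i)$. Only one group contains $e$, and it consists of the words that fix $i$. Multiplying over the groups gives
\begin{equation}
\Psi(\pi):=\frac1n\bbE\Big|\bigcup_{w}\pi_w^{-1}(\Theta_w)\Big|=1-2^{-|\calW|}\big(1+\beta[\val(\pi)-D(\{e\})]\big). \label{eq:Psi}
\end{equation}
Thus no algorithm approximates $\Psi^*:=\inf_{n,\pi}\Psi(\pi)$.

Let $\bbF$ be the field with $2^d$ elements and put $\kappa=\sqrt d$. A \emph{labeling} is a jointly distributed family of vectors $a^w$ ($w\in\calW$) and $u^s,v^s$ ($s\in\calG$) in $\bbF^n$. We put $(u^{s^{-1}},v^{s^{-1}}):=(v^s,u^s)$. The vectors $a^e$ and $v^s$, $s\in\calG$, are called \emph{free}.

A \emph{probe} is a list of such vectors or their sums, together with a rule that marks some of their entries as \emph{active}. The marking is i.i.d.\ across positions and independent of the labeling. For a small rational $\eps>0$ we use the following probes.
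\begin{enumerate}
\item[(P1)] $(u^s,v^s)$ for $s\in\calG$, with all entries active.
\item[(P2)] $(a^w,a^{sw})$ and $(a^w+u^s,a^{sw}+v^s)$ for each word $sw\in\calW$ with first letter $s$, with all entries active.
\item[(P3)] $(u^s,v^s)$ for $s\in\calG$, with entries active independently, with probability $3/8$ in $u^s$ and $\eps$ in $v^s$.
\item[(P4)] $(a^w)_{w\in\calW}$, with $a^w$ active on $\Theta_w$.
\end{enumerate}
Order the active entries of a probe first by vector and then by position. An entry is \emph{new} if its conditional probability, given the marking and the earlier active entries, is less than $2^{-\kappa}$. The \emph{score} of the probe is the expected number of new entries divided by $n$.

In the \emph{honest labeling} of $\pi$, the free vectors are independent and uniform, $v^s_{\pi_s(i)}=u^s_i$, and $a^w_{\pi_w(i)}=a^e_i$. The entries of each probe then fall into $n$ classes of equal entries, with one entry from each vector in every class. The expected fraction of classes that contain an active entry is $1$ for (P1) and (P2), and $3/8+5\eps/8$ for (P3). We call these numbers the \emph{targets}. For (P4) the fraction is $\Psi(\pi)$.

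Write $h(\cdot)=H(\cdot)/(nd)$. For a random set $S$, the variable $u_S$ is understood to include $S$. A set carries at most $n$ bits. So for every random $S$, however it depends on $u$,
\begin{equation}
\bbE|S|/n-(1-h(u))\le h(u_S)\le\bbE|S|/n+1/d. \label{eq:sets}
\end{equation}
An entry that is not new lies in a list of at most $2^\kappa$ values. Its conditional entropy is therefore at most $1+\kappa+d\Pr(\text{new})$. Summing gives
\begin{equation}
\text{score}\ge h(\text{active entries})-O(d^{-1/2}), \label{eq:score}
\end{equation}
and the same holds for the first vector of a probe alone. Until Section~\ref{sec:gadget}, implied constants depend only on the subgroup test and are computable from it.

\subsection{Recovering a Permutation}
Let $u,v$ be random vectors in $\bbF^n$. Let $T$ be an independent set that contains each index independently with probability $\eps$, and put $\omega=(u,v,T)$. For each fixed $S\subseteq[n]$ define the following functions of $\omega$:
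\[
F_j^-(S)=\mathbf 1\{P(v_j|u_S,v_{T\cap[j-1]})\ge2^{-\kappa}\},\qquad
F_j(S)=\mathbf 1\{P(v_j|u_S,v_{T\cap[j-1]})\ge2^{-2\kappa}\}.
\]
Expectations in this subsection include a uniform $j\in[n]$.

\begin{lemma}\label{lem:rigid}
Suppose that $d^{-1/2}\le\eps$ and $h(u),h(v)\ge1-O(\eps)$. Suppose also that $\bbE F_j^-(R)\ge3/8-O(\eps)$, where $R$ is an independent i.i.d.\ set of density $3/8$. Then there is a permutation $\pi$, depending on $\omega$, such that $h(v_{\pi(S)}|u_S)=O(\eps)$ whenever $S$ is uniform and independent of $\omega$.
\end{lemma}
\begin{IEEEproof}
Given $u_S$ and $v_T$, each $v_j$ with $F_j(S)=1$ lies in a list of at most $2^{2\kappa}$ values. Since $h(v_T)=O(\eps)$, we have
\begin{equation}
h(v_J|u_S)=O(\eps)\quad\text{for every random set }J\subseteq\{j:F_j(S)=1\}. \label{eq:list}
\end{equation}

\emph{Step 1: the means.} Let $m_j(\omega)$ be the mean of $F_j(S)$ over a uniform $S$, and let $J=\{j:m_j>1/2\}$. Shearer's inequality gives $I(v_J;u_S|S)\le[nd-H(u)+H(v_J)]/2$. Together with \eqref{eq:sets}, this yields $h(v_J|u_S)\ge\bbE|J|/(2n)-O(\eps)$. On the other hand, \eqref{eq:list} gives $h(v_J|u_S)\le n^{-1}\bbE\sum_{j\in J}(1-m_j)+O(\eps)$. Therefore
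\begin{equation}
\bbE(m_j-1/2)^+=O(\eps). \label{eq:mean}
\end{equation}

\emph{Step 2: $F_j$ depends on one index.} Let $S,S'$ be uniform sets, independent of $\omega$, with correlation $1/2$ in each coordinate. Then $R=S\cap S'$ has density $3/8$. At most $2^\kappa$ values of $v_j$ make $F_j^-(R)=1$, so
\begin{equation}
\Pr\big(F_j^-(R)=1,\ F_j(S)=0\big)\le2^{\kappa}2^{-2\kappa}=O(\eps), \label{eq:mono}
\end{equation}
and likewise for $S'$. Let $W_j(\omega)$ be the Fourier weight of $F_j$ above level one. The Fourier formula for noise stability gives
\[
\frac38-O(\eps)\le\bbE F_j(S)F_j(S')\le\bbE\Big[\frac{m_j+m_j^2}2-\frac{W_j}4\Big].
\]
With \eqref{eq:mean}, this implies $\bbE|m_j-1/2|+\bbE W_j=O(\eps)$. By the FKN theorem there is an index $\phi(j)$, depending on $\omega$, such that $F_j(S)=G_j(S)$ except with probability $O(\eps)$. Here $G_j(S)$ is either $\mathbf 1\{\phi(j)\in S\}$ or $\mathbf 1\{\phi(j)\notin S\}$, with a choice that depends on $(\omega,j)$.

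Given $(\omega,j,R)$, the event $G_j(S)=0$ has probability at least $1/5$, unless $G_j$ is of the first kind and $\phi(j)\in R$. So \eqref{eq:mono} gives $\bbE F_j^-(R)\le\frac38\Pr(\text{first kind})+O(\eps)$. Hence the second kind has probability $O(\eps)$. By \eqref{eq:list},
\begin{equation}
h(v_{\phi^{-1}(S)}|u_S)=O(\eps). \label{eq:phi}
\end{equation}

\emph{Step 3: $\phi$ is almost a bijection.} Let $S''$ agree with $S$ on the image of $\phi$ and with the complement of $S$ elsewhere. Then $S''$ is also uniform and independent of $\omega$, and $\phi^{-1}(S'')=\phi^{-1}(S)$. Apply \eqref{eq:phi} to both sets and use $H(Z)\le I(X;Y)+H(Z|X)+H(Z|Y)$. With \eqref{eq:sets}, we obtain
\[
\frac12-O(\eps)\le h(v_{\phi^{-1}(S)})\le\frac{\bbE|S\cap S''|}{n}+O(\eps)=\frac{\bbE|\phi([n])|}{2n}+O(\eps).
\]
So $\phi$ can be made a bijection by changing $O(\eps n)$ values on average. Let $\pi$ be the inverse of this bijection.
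\end{IEEEproof}

\subsection{A Lower Bound on the Total Score}
\begin{lemma}\label{lem:sound}
Given a rational $\zeta>0$, one can compute $\eps$, a number $d_0$, and positive integer multiplicities for the probes (P1)--(P3) with the following property. Let $c$ be the sum of their targets, counted with multiplicity, and use (P4) once. If $d\ge d_0$, then every labeling with $h(\text{free vectors})\ge|\calG|+1-d^{-1/2}$ has total score at least $c+\Psi^*-\zeta$.
\end{lemma}
\begin{IEEEproof}
List the probes (P1), (P2), (P3) in this order. Within (P2), order the words by length, starting with the generators. Let $x_l$ be the score of the $l$-th probe minus its target, and let $\Delta_l=d^{-1/2}+\sum_{k\le l}x_k^+$. We first show that
\begin{equation}
x_l\ge-C\Delta_{l-1} \label{eq:hier}
\end{equation}
for an integer $C$ that depends only on the subgroup test. The signs $\approx$ and $\gtrsim$ allow an error $O(\Delta_k)$, where $k$ is the last probe examined so far.

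For (P1), $h(u^s,v^s)\ge h(v^s)\gtrsim1$. By \eqref{eq:score} this gives \eqref{eq:hier}, and afterwards $h(u^s,v^s)\approx1$.

For (P2), assume inductively that $h(a^w)\approx1$ and $h(a^e|a^w)\approx0$. Put $X=(a^w,a^{sw})$ and $X'=(u^s,v^s)$. Then $h(X)\gtrsim1$. The pair $(X,X')$ nearly determines two free vectors, so $h(X,X')\gtrsim2$ and $h(X+X')\ge h(X,X')-h(X')\gtrsim1$. This gives \eqref{eq:hier} for both probes.

Afterwards $h(X)\approx h(X')\approx h(X+X')\approx1$. Hence $I(X;X+X')/(nd)\approx0$ and $I(X';X+X')/(nd)\approx0$. As in the entropic sumset calculus~\cite{GMT}, every linear map $\rho$ satisfies
\[
H(\rho X)-H(\rho X')=I(\rho X;\rho X+\rho X')-I(\rho X';\rho X+\rho X'),
\]
and both terms on the right are small by data processing. Conditioning on two sets costs at most $2n$ bits. So for arbitrary random sets $S$ and $S'$,
\begin{equation}
h(a^w_S,a^{sw}_{S'})\approx h(u^s_S,v^s_{S'}). \label{eq:copy}
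\end{equation}
In particular $h(u^s)\approx1$ and $h(a^{sw})\approx h(v^s)\approx1$. In the last step, either $v^s$ is free, or $v^s=u^{s^{-1}}$ was treated with the generator $s^{-1}$. Since $h(X)\approx1$, we get $h(a^w|a^{sw})\approx0$, which continues the induction.

For (P3), let $R$ and $T$ be the active sets. Shearer's inequality and \eqref{eq:sets} give $h(u^s_R,v^s_T)\gtrsim\frac38h(u^s)+\frac58h(v^s_T)\gtrsim\frac38+\frac58\eps$. This proves \eqref{eq:hier}.

Put $K=\lceil4/\eps^2\rceil$ and define the multiplicities backwards by $n_l=K+C\sum_{k>l}n_k$. Since \eqref{eq:hier} implies $x_l\ge x_l^+-C\Delta_{l-1}$, we get, for large $d_0$,
\[
\sum_ln_lx_l\ge K\sum_lx_l^+-Cd^{-1/2}\sum_ln_l\ge K\sum_lx_l^+-\eps .
\]
If $\sum_lx_l^+\ge\eps^2/2$, the right-hand side exceeds $1\ge\Psi^*$ and we are done. Otherwise every $\Delta_l$ is at most $\eps^2$, again for large $d_0$. It remains to show that (P4) then scores at least $\Psi^*-O(\eps)$.

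In (P3), the entries of $u^s$ contribute at least $3/8-O(\eps^2)$ to the score. Those of $v^s$ contribute exactly $\eps(1-\bbE F_j^-(R))$. Hence $\bbE F^-_j(R)\ge3/8-O(\eps)$, and Lemma~\ref{lem:rigid} gives a random permutation $\pi_s$ for each $s\in\calG$.

Let $\omega$ now comprise the labeling and the sets $T$ for all generators. If $S$ is uniform and independent of $\omega$, then so is its image under any permutation that depends on $\omega$. Therefore $h(u^s_S,v^s_{\pi_s(S)})\le1/2+O(\eps)$ both for generators $s$ and for their inverses. By \eqref{eq:copy} and \eqref{eq:sets},
\[
h\big(a^w_S\,\big|\,a^{sw}_{\pi_s(S)}\big)=O(\eps).
\]
Applying this along the letters of a word gives $h(a^e_{\pi_w^{-1}(\Theta_w)}|a^w_{\Theta_w})=O(\eps)$ for every $w\in\calW$. Let $U=\bigcup_w\pi_w^{-1}(\Theta_w)$. By \eqref{eq:score}, \eqref{eq:sets} and \eqref{eq:Psi}, the score of (P4) is at least
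\[
h(a^e_U)-O(\eps)\ge\bbE|U|/n-O(\eps)=\bbE\Psi(\pi)-O(\eps)\ge\Psi^*-O(\eps).
\]
It suffices to take $\eps$ to be a small multiple of $\zeta$.
\end{IEEEproof}

\subsection{A Channel That Measures the Score}\label{sec:gadget}
For a memoryless channel with two inputs $A,B$ and two outputs $O_1,O_2$, put
\[
\Phi^*:=\sup_n\sup_{P_{A^nB^n}}\frac1n\big[I(A^n;O_1^n)+I(B^n;O_2^n)-I(A^n;B^n)\big].
\]

\begin{lemma}\label{lem:gadget}
Given $\zeta$, one can compute such a channel with rational transition probabilities, and a rational $c'$, such that $|\Phi^*-(c'-\Psi^*)|\le2\zeta$.
\end{lemma}
\begin{IEEEproof}
Number the probes of Lemma~\ref{lem:sound}, with repetitions, by $l=1,\dots,m$. Implied constants may now depend on this list, but not on $d$ or $n$, and they remain computable. Put $t_l=d^{6^l}$ and $p_l=t_l^{-2/3}$.

A letter $A$ consists of the entries of a labeling at one position. For each vector in each probe $l$, a letter $B$ contains a mask bit $b$ and a polynomial $f$ over $\bbF$ of degree less than $t_l$. The output $O_1$ consists of the free entries. The output $O_2$ consists of
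\begin{itemize}
\item the markings, which the channel draws independently for each probe;
\item the bit $\Tr f(a)+b$ for each active entry $a$, where $\Tr:\bbF\to\bbF_2$ is the trace;
\item each polynomial of probe $l$, independently with probability $p_l$, and an erasure otherwise.
\end{itemize}
We drop the superscript $n$. Let $\Theta$ denote all the markings and erasure patterns. For probe $l$, let $f_l$ be all its polynomials, $V_l$ the unerased ones, and $y_l$ its active bits $\Tr f(a)$. Put $y=(y_1,\dots,y_m)$. Let $\delta_0$ and $\delta_l$ be the amounts by which $H(O_1)$ and $H(V_l|\Theta)$ fall short of their values under uniform inputs.

We have $H(O_2|B,\Theta)=H(y|B,\Theta)$ and $I(A;B)+H(y|B,\Theta)=I(A;B,y|\Theta)$. Therefore
\begin{equation}
I(A;O_1)+I(B;O_2)-I(A;B)\le nc_0-\Lambda,\qquad\Lambda:=\sum_{l=0}^m\delta_l+I(A;B,y|\Theta). \label{eq:Lambda}
\end{equation}
Here the rational number $c_0$ is the expected number of bits per position in $O_1$, the $V_l$ and the masked bits. We take $c'=c_0-c$.

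\emph{Lower bound on $\Phi^*$.} Take the honest labeling of $\pi$. Give each class of each probe one independent uniform polynomial, and let all masks be independent and uniform. Then \eqref{eq:Lambda} is an equality and $\delta_0=I(A;B)=0$. A loss in $V_l$ occurs only when two polynomials of one class are unerased, so $\delta_l=O(np_l^2t_ld)=O(n/d)$. Each class with an active entry contributes at most one bit to $H(y|B,\Theta)$. Hence $\Lambda/n\le c+\Psi(\pi)+O(1/d)$.

\emph{A one-letter inequality.} Let $a\in\bbF$ and a polynomial $f$ of degree less than $t$ have any joint law, and let $z=\Tr f(a)$. We claim that
\begin{equation}
I(a;f,z)\ge\Pr\big(P(a|f,z)\le t^{-2}\big)-\frac{td-H(f)+2}{t}. \label{eq:hash}
\end{equation}
Draw $t$ conditionally independent copies of $a$ given $(f,z)$, and let $r$ be the number of distinct values among them. Given the copies and $z$, the polynomial satisfies $r$ independent binary linear equations, by interpolation. So
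\[
tI(a;f,z)\ge I(\text{copies};f,z)\ge H(f)-(1+td-\bbE r).
\]
A copy whose conditional probability is at most $t^{-2}$ coincides with another copy with probability at most $1/t$. Thus $\bbE r\ge t\Pr(P(a|f,z)\le t^{-2})-1$, and \eqref{eq:hash} follows.

\emph{Upper bound on $\Phi^*$.} Consider any input law. Since $c+\Psi^*\le m$, we may assume that $\Lambda\le mn$. Let $f_{l,i}$ range over the polynomials of probe $l$. Then
\[
H(V_l|\Theta)\le I(A;B)+H(f_{<l})+p_l\sum_iH(f_{l,i}|A,f_{<l}).
\]
We have $p_1t_1=d^2$. For $l\ge2$ we have $p_lt_l=t_{l-1}^2$ and $H(f_{<l})=O(ndt_{l-1})$. Consequently
\begin{equation}
\frac1{t_l}\sum_i\big[t_ld-H(f_{l,i}|A,f_{<l})\big]\le\frac{\Lambda+H(f_{<l})}{p_lt_l}=O(n/d). \label{eq:def}
\end{equation}

Fix $\Theta$ and put $Z_l=(f_{<l},y_{<l})$. Let $a_1,a_2,\dots$ be the active entries of probe $l$ in order, and let $E_i$ consist of the polynomial and the trace bit of $a_i$. By the chain rule,
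\[
I(A;f_l,y_l|Z_l)\ge\sum_iI(a_i;E_i|a_{<i},Z_l).
\]
Apply \eqref{eq:hash} given $(a_{<i},Z_l)$, which is a function of $(A,f_{<l})$. By \eqref{eq:def}, the last sum is at least
\[
\sum_i\Pr\big(P(a_i|a_{<i},Z_l,E_i)\le t_l^{-2}\big)-O(n/d).
\]

Suppose that $a_i$ is new but $P(a_i|a_{<i},Z_l,E_i)>t_l^{-2}$. Then the information density between $a_i$ and $(Z_l,E_i)$ given $a_{<i}$ exceeds $\kappa-2\log t_l$, which is at least $\kappa/2$ for large $d$. The negative part of an information density has mean at most one. By Markov's inequality, this event therefore has probability at most $2[1+I(a_i;B,y|a_{<i})]/\kappa$. Summed over $i$ and averaged over $\Theta$, these bounds give $O((n+\Lambda)/\kappa)=O(n/\kappa)$.

Summing over $l$, we conclude that $\Lambda/n$ is at least the total score minus $O(d^{-1/2})$. Since $\delta_0\le mn$, Lemma~\ref{lem:sound} applies for large $d$. It gives $\Lambda/n\ge c+\Psi^*-\zeta-O(d^{-1/2})$. A sufficiently large $d$ now proves the lemma.
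\end{IEEEproof}

\subsection{Passing to a Broadcast Channel}
The input alphabets $\calA$ and $\calB$ of the channel in Lemma~\ref{lem:gadget} are abelian groups. Define a BC whose input consists of $r+1$ \emph{shares} in $\calA$ and $r+1$ shares in $\calB$. Their sums $A$ and $B$ are fed to that channel. Receiver 1 sees $O_1$ and the shares of $A$, with one uniformly chosen share erased. Receiver 2 sees $O_2$ and the shares of $B$ in the same way.

\begin{lemma}\label{lem:share}
Let $\ell=\log(|\calA||\calB|)$. The sum capacity of this BC lies between $r\ell+\Phi^*$ and $r\ell+\Phi^*+\ell/(r+1)$.
\end{lemma}
\begin{IEEEproof}
Let $K_1$ and $K_2$ be all the shares of $A$ and of $B$ in $n$ uses. For the lower bound, take them conditionally independent and uniform given $(A,B)$. The unerased shares are then uniform and independent of $(A,B,O_1,O_2)$, and $I(K_1;K_2)=I(A;B)$. Now apply \eqref{eq:marton} with $U_j=K_j$.

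For the upper bound, take any code and put $U_j=(M_j,K_j)$. By Shearer's inequality,
\begin{align*}
I(M_1;Y_1)&=I(U_1;Y_1)-I(K_1;Y_1|M_1)\\
&\le nr\log|\calA|+I(A;O_1)+I(U_1;B|A)-\tfrac r{r+1}H(K_1|M_1),
\end{align*}
and symmetrically for receiver 2. The messages are independent, so
\[
H(K_1|M_1)+H(K_2|M_2)\ge I(U_1;U_2)\ge I(A;B)+I(U_1;B|A)+I(U_2;A|B)=:\Xi.
\]
Adding the two bounds gives $\sum_jI(M_j;Y_j)\le n(r\ell+\Phi^*)+\Xi/(r+1)$. Since $\Xi\le H(A,B)\le n\ell$, Fano's inequality completes the proof.
\end{IEEEproof}

Take $r\ge\ell/\zeta$. By Lemmas~\ref{lem:gadget} and~\ref{lem:share}, an estimate of the sum capacity to within $\zeta$ gives $\Psi^*$ to within $4\zeta$. By \eqref{eq:Psi} and~\cite{AL1,AL2}, no algorithm provides such estimates. This proves Proposition~\ref{prop}. \hfill\IEEEQED

\end{document}
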